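# A class number formula for the $p$-adic iterated integrals of exotic weight one forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Darmon, Lauder and Rotger conjectured that the $p$-adic iterated integral attached to two weight one newforms $g$ and $h$ is a $2\times2$ regulator of units divided by the logarithm of a Stark unit. We consider the case where $g$ has complex multiplication by a field in which $p$ splits and $h$ is arbitrary, possibly icosahedral. We prove the product of the conjectured formulas over a Galois orbit. This gives the conjecture itself for infinitely many partners $g$ of every tetrahedral form $h$, with irreducible tensor product. The main tool is a refined $p$-adic class number formula for extensions of an imaginary quadratic field. Leopoldt's conjecture is not assumed.

## 1. Introduction

This article concerns the conjecture of Darmon, Lauder and Rotger [DLR2] relating $p$-adic iterated integrals of weight one forms to units in number fields. We study it for pairs of forms for which no construction of the relevant units is known.

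Let $g\in S_1(N_g,\chi_g)$ and $h\in S_1(N_h,\chi_h)$ be newforms and put $N=N_gN_h$. Let $V_g,V_h$ be their Artin representations and $H$ the field cut out by $V_g\oplus V_h$. Throughout, $L$ is a Galois number field which is large enough in terms of $g$ and $h$ alone. We write $x\doteq y$ if $x=cy$ with $c\in L^\times$.

Fix a prime $p\ge5$ not dividing $N$, and embeddings of $\bar{\mathbb Q}$ in $\mathbb C$ and $\mathbb C_p$. Let $\alpha,\beta$ be the roots of the $p$-th Hecke polynomial of $g$. We assume:

- **(H1)** $g=\theta(\psi)$ for a finite order character $\psi$ of an imaginary quadratic field $K$ in which $p=\mathfrak p\bar{\mathfrak p}$ splits;
- **(H2)** $\alpha\ne\beta$;
- **(H3)** $h$ is not the dual $g^*$ of $g$.

Here $\mathfrak p$ is the prime given by the embedding in $\mathbb C_p$. Replacing $\psi$ by its conjugate $\psi'$ under $\mathrm{Gal}(K/\mathbb Q)$ if necessary, we have $\beta=\psi(\mathfrak p)$.

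Let $V_g^\alpha,V_g^\beta$ be the eigenlines of arithmetic Frobenius. The space $\mathrm{Hom}_{G_{\mathbb Q}}(V_g\otimes V_h,\mathcal O_H^\times\otimes L)$ has dimension two. Choose a basis $\Phi_1,\Phi_2$ of it and a basis $v_1,v_2$ of $V_g^\beta\otimes V_h$, and set
$$R(g_\alpha,h)=\det\big(\log_p\Phi_i(v_l)\big).$$
Let $u_{g_\alpha}$ span the line of $\mathcal O_H^\times\otimes L$ on which $G_K$ acts by $\psi/\psi'$. Its logarithm is non-zero by Brumer's theorem [Br].

By [DLR2, §4], the iterated integral may be replaced by the non-critical value $L_p(g_\alpha,h,1)$ of the Hida–Rankin $p$-adic $L$-function. In the absence of an exceptional zero, the conjecture reads
$$L_p(g_\alpha,h,1)\overset{?}{\doteq}\frac{R(g_\alpha,h)}{\log_p u_{g_\alpha}}.\tag{1}$$

It is proved in [DLR2] when $h$ is also a theta series of $K$. The regulator is then a product of logarithms of elliptic units. Rivero and Rotger [RR] proved the conjecture of [DLR2] for pairs $(g,g^*)$ by Galois deformation theory, and Maksoud [Ma] treated an Eisenstein analogue. In all these cases $V_g\otimes V_h$ is reducible.

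Put $\rho=\psi\otimes V_h|_{G_K}$, so that $V_g\otimes V_h=\mathrm{Ind}\,\rho$. Choose $\mathcal T\subset G_{\mathbb Q}$ such that the $\rho^\tau$, $\tau\in\mathcal T$, are the distinct Galois conjugates of $\rho$. Let $e\in\{0,1,2\}$ be the number of roots $\gamma$ of the $p$-th Hecke polynomial of $h$ with $\alpha\gamma=1$.

**Theorem A.** *If $e=0$, then*
$$\prod_{\tau\in\mathcal T}L_p(g^\tau_\alpha,h^\tau,1)\doteq\prod_{\tau\in\mathcal T}\frac{R(g^\tau_\alpha,h^\tau)}{\log_p u_{g^\tau_\alpha}}.$$
*In general, let $L_p(\mathbf g,h)(j)$ be the value at $s=1$ in weight $j+1$ along the Hida family $\mathbf g$ through $g_\alpha$, and let $v$ generate a positive power of $\bar{\mathfrak p}$. Then*
$$\lim_{j\to0}\prod_{\tau\in\mathcal T}\frac{L_p(\mathbf g^\tau,h^\tau)(j)}{j^e}\doteq\prod_{\tau\in\mathcal T}\frac{\log_p(v)^e\,R(g^\tau_\alpha,h^\tau)}{\log_p u_{g^\tau_\alpha}}.$$

**Theorem A′.** *Suppose that $h$ is exotic, $\psi^2\chi_h|_{G_K}=1$ and $e=0$.*

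1. *Conjecture (1) holds if $h$ is tetrahedral, or if $h$ is octahedral and $K$ is the quadratic subfield of its $S_4$-extension. In these cases $V_g\otimes V_h$ is irreducible.*
2. *Otherwise the products in Theorem A have at most two factors.*

*Every exotic $h$ admits infinitely many cuspidal $g=\theta(\psi)$ with $\psi^2\chi_h|_{G_K}=1$.*

**Remark 1.1.** Theorem A falls short of the full conjecture, since it does not separate Galois conjugates. It is the $p$-adic counterpart of Stark's conjecture for rational characters [Ta, II.6], which rests on the class number formula.

The class number formula underlying Theorem A is the following. Let $E/K$ have degree $n$ and $K$-embeddings $\sigma_1,\dots,\sigma_n$. Let $R_{\mathfrak p}(E)$ be a maximal minor of the matrix $(\log_p\sigma_i(u_l))$, where the $u_l$ are fundamental units. The period $\Omega$ and the Hecke character $[\,\cdot\,]^j$ are defined in §2.1.

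**Theorem B.** *If $E$ is unramified at $p$, then as $j=m!\to\infty$,*
$$j\left(\frac{(j-1)!}{\Omega^j}\right)^{n}\sum_{\mathfrak b\subset\mathcal O_E}[\mathrm N_{E/K}\mathfrak b]^{-j}\ \longrightarrow\ \pm\frac{h_ER_{\mathfrak p}(E)}{|\mu_E|}\prod_{\mathfrak P\mid\mathfrak p}\Big(1-\frac1{\mathbf N\mathfrak P}\Big)\quad\text{in }\mathbb C_p .$$

This is the analogue, for the $p$-adic zeta functions of Colmez–Schneps [CS] and Kings–Sprang [KS], of Colmez's residue formula for totally real fields [Co].

The proofs have three ingredients.

**(I)** In §3 we express the sums in Theorem B through an equivariant coherent class on an abelian variety. This idea is due to Kings and Sprang [KS]; see also [BCG]. We construct the variant we need.

**(II)** In §4 we compute the equivariant class of the origin in a formal torus. This local computation produces the regulator.

**(III)** Artin induction would now give Theorem A if one could divide by the regulators $R_{\mathfrak p}(E)$, but their non-vanishing is a form of Leopoldt's conjecture. To avoid it, we prove in §5 a refinement of Theorem B in the style of Gross [Gr], using cocycles of Dasgupta and Spiess [DS]. In §6 we make the refined regulators non-zero by choosing auxiliary primes, and pass to a limit along an ultrafilter, a device borrowed from Scholze's form of Taylor–Wiles patching [Sc]. The modularity of $h$ allows us to specialize after dividing.

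## 2. Preliminary concepts

### 2.1. Hecke characters and interpolation

Let $F\subset\mathbb C_p$ be a sufficiently large finite extension of $\widehat{\mathbb Q_p^{\rm ur}}$, containing $L$, $H$ and $\mu_p$. Let $\mathcal O$ be its ring of integers and $\mathcal O_0=\mathcal O\cap\bar{\mathbb Q}$.

Fix an elliptic curve $A_0/\mathcal O_0$ with complex multiplication by $\mathcal O_K$, and a generator $\omega$ of its invariant differentials, with period lattice $\Omega\mathcal O_K$. Since $p$ splits, there is an isomorphism $\hat A_0\simeq\hat{\mathbb G}_m$ over $\mathcal O$. It takes $\omega$ to $\Omega_p\,dt/(1+t)$ with $\Omega_p\in\mathcal O^\times$.

Let $w$ be a sufficiently divisible multiple of $4(p-1)h_K|\mu_K|$, with $\Omega_p^w\equiv1\pmod p$. From now on $j$ is a large multiple of $w$, and $\lim$ means the $p$-adic limit along $j=m!$. If $\mathfrak b$ is an ideal of $K$ and $\mathfrak b^{h_K}=(b)$, put
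$$[\mathfrak b]^j=b^{j/h_K},\qquad \log_p[\mathfrak b]=h_K^{-1}\log_pb.$$

An *auxiliary prime of level $r$* is a prime $q\nmid N$, with $q\equiv1\pmod{p^r}$, which splits completely in $H$ into principal ideals. It comes with a surjection $\mathrm{ind}:\mathbb Q_q^\times\to\mathbb Z/p^r$ that kills $q$. Put
$$\mathcal A_r=\mathcal O\langle x\rangle[S]/\big((1+S)^{p^r}-1\big),\qquad \varepsilon(b)=(1+S)^{\mathrm{ind}(b)},$$
where $\mathcal O\langle x\rangle$ is the ring of restricted power series.

A function $\Phi(j)$ with values in $\mathcal O[S]/((1+S)^{p^r}-1)$ is *analytic* if there is $\tilde\Phi\in\mathcal A_r$ such that $\Phi(j)\equiv\tilde\Phi(j/w)\pmod{p^{j/2}}$ for all large $j$. The interpolation $\tilde\Phi$ is unique and compatible with products. We write $j$ also for $wx$. For example, $[\mathfrak b]^j$ is analytic if $\mathfrak b$ is prime to $\mathfrak p$.

A scalar function $\Phi$ is *meromorphic* if $\eta\Phi$ is analytic for some scalar analytic $\eta$ with $\tilde\eta\ne0$. It then has an expansion $\tilde\Phi\in F((j))$. If $\tilde\Phi=cj^i+O(j^{i+1})$, then $\lim j^{-i}\Phi(j)=c$.

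For a representation $W$ of $G=\mathrm{Gal}(H/K)$, define the absolutely convergent product
$$Z_q(W,j)=\left(\frac{(j-1)!}{\Omega^j}\right)^{\dim W}\prod_{\mathfrak l\nmid q}\det\Big(1-[\mathfrak l]^{-j}\varepsilon(\mathbf N\mathfrak l)\,\mathrm{Fr}_{\mathfrak l}\ \Big|\ W^{I_{\mathfrak l}}\Big)^{-1}.$$
Define $Z(W,j)$ in the same way, without $\varepsilon$ and with all primes $\mathfrak l$ of $K$. Both are multiplicative in $W$. So is
$$\mathrm{vol}(W)=\det(1-p^{-1}\mathrm{Fr}_{\mathfrak p}\mid W).$$
For $K\subset E\subset H$ we write $E$ in place of $\mathrm{Ind}_E^K1$ in these symbols.

### 2.2. The Hida–Rankin $p$-adic $L$-function

Put $\psi_j=\psi[\,\cdot\,]^j$. The forms $g_j=\theta(\psi_j)\in S_{j+1}(N_g,\chi_g)$ belong to the Hida family $\mathbf g$. Their Hecke roots at $p$ are $\alpha_j=\alpha[\bar{\mathfrak p}]^j$ and $\beta_j=\beta[\mathfrak p]^j$. With Petersson products taken on $\Gamma_0(N_g)$, set
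$$\Pi(j)=\pi^{2j}\langle g_j,g_j\rangle/\Omega^{2j}.$$

The next lemma is well known; compare [DLR1, §3].

**Lemma 2.1.** *A non-zero constant multiple of $\Pi$ is analytic, and $\lim\Pi(j)\doteq\log_pu_{g_\alpha}$.*

*Proof.* Rankin's formula and $L(\mathrm{ad}^0g_j,s)=L(\chi_K,s)L(\psi_j'/\psi_j,s)$ give
$$\langle g_j,g_j\rangle=c(j)\,j!\,\pi^{-j-1}L(\psi'_j/\psi_j,1).$$
Here $c(j)$ is a product of a constant, $4^{-j}$ and Euler factors at $N_g$. It is $p$-adically analytic near $j=0$, with value in $L^\times$ there.

Katz's $p$-adic $L$-function [dS, II.4.14] takes a character $\lambda$ of type $b^k\bar b^{-l}$, with $0\le l<k$ and conductor prime to $p$, to
$$\Big(\frac{\Omega_p}{\Omega}\Big)^{k+l}\Big(\frac{2\pi}{\sqrt{|D_K|}}\Big)^{l}(k-1)!\,\Big(1-\frac{\lambda(\mathfrak p)}p\Big)\big(1-\lambda^{-1}(\bar{\mathfrak p})\big)L(\lambda^{-1},0).$$
Take $\lambda=\mathbf N\psi_j/\psi_j'$, so that $(k,l)=(j+1,j-1)$. The two Euler factors are $1$ modulo $p^{j-1}$. This gives the first claim, and identifies $\lim\Pi(j)$ with Katz's value at $\mathbf N\psi/\psi'$, up to $L^\times$.

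By the functional equation and the $p$-adic Kronecker limit formula [dS, II.6.4, II.5.2], that value is $\doteq(1-\beta/\alpha)\log_pu_{g_\alpha}$. Now use (H2). ∎

Hida's function ([Hi]; see also [KLZ, §2.7] and [DLR2, §4]) satisfies
$$L_p(\mathbf g,h)(j)=\frac{\prod_\gamma\big(1-\frac1{\alpha_j\gamma}\big)\big(1-\frac{\beta_j\gamma}p\big)}{\big(1-\frac{\beta_j}{\alpha_j}\big)\big(1-\frac{\beta_j}{p\alpha_j}\big)}\cdot\frac{L^{\rm imp}(g_j,h,1)}{2^{j+2}\pi^2\langle g_j,g_j\rangle}.$$
Here $\gamma$ runs over the Hecke roots of $h$ at $p$, and $L^{\rm imp}$ is the imprimitive Rankin $L$-function. The function is regular at $j=0$, because the eigencurve is étale over weight space at $g_\alpha$ [BeDi]. Its value there is $L_p(g_\alpha,h,1)$.

**Lemma 2.2.** *There are constants $c_j$ with $\lim c_j\in L^\times$ such that*
$$L_p(\mathbf g,h)(j)=c_j\prod_\gamma\Big(1-\frac{[\bar{\mathfrak p}]^{-j}}{\alpha\gamma}\Big)\frac{Z(\rho^\vee,j)}{\Pi(j)}.$$

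*Proof.* The factors involving $\beta_j$ tend to $1$. The ratio of the imprimitive and primitive $L$-values tends to a product of terms $1-\zeta\ell^{-i}$, with $\zeta$ a root of unity, $\ell\mid N$ and $i\ge1$.

The primitive function is $L(\rho[\,\cdot\,]^j,s)$, with gamma factor $\Gamma_{\mathbb C}(s)^2$. Its functional equation gives
$$L(\rho[\,\cdot\,]^j,1)=\epsilon_j\,(2\pi)^{2-2j}\,\Omega^{2j}Z(\rho^\vee,j).$$
Since $[\,\cdot\,]^j$ is unramified, $\epsilon_j=\epsilon_0[\mathfrak m]^j$ with $\epsilon_0\in L^\times$ and $\mathfrak m$ prime to $p$. Hence $\epsilon_j\to\epsilon_0$. ∎

### 2.3. Tame twists

Let $\mathcal E_N$ be the product over $\mathfrak l\mid N$ of the determinants occurring in $Z_q(\rho^\vee,j)$.

**Proposition 2.3.** *There is a scalar analytic $\eta$ with $\tilde\eta\ne0$, independent of $q$ and $r$, such that $\eta\,\mathcal E_NZ_q(\rho^\vee,j)$ is analytic.*

*Proof.* Let $M=N^3q^2$, and regard $\chi=(\chi_g\chi_h)^{-1}\varepsilon^2$ as a character modulo $M$. Put
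$$h'=\sum_{(m,M)=1}\varepsilon(m)\overline{a_m(h)}\,e^{2\pi imz},\qquad E_j=\frac{(j-1)!}{(2\pi i)^j}\sum_{(c,d)\neq(0,0)}\frac{\chi(d)}{(cMz+d)^j}.$$
Let $\Phi_j$ be the trace of $h'E_j$ from $\Gamma_0(M)$ to $\Gamma_0(N_g)$, with character $\chi_g$. Unfolding gives
$$\frac{\langle g_j,\Phi_j\rangle}{\langle g_j,g_j\rangle}=\frac{2}{8^j}\cdot\frac{\mathcal E_NZ_q(\rho^\vee,j)}{\Pi(j)}.\tag{2}$$

By the $q$-expansion principle, $\Phi_j$ is an $\mathcal O[S]$-linear combination, independent of $j$, of products of two forms. The first is a $p$-integral cusp form of weight one. The second is the normalized Eisenstein series of weight $j$ attached to a primitive class in $(\mathbb Z/M)^2$.

Every Fourier coefficient of such an Eisenstein series is $M^{-j}\int_{\mathbb Z_p}y^{j-1}d\mu$ for an $\mathcal O$-valued measure $\mu$. For the constant term this holds because $1-\zeta_M$ is a $p$-adic unit. Restricting the measures to $\mathbb Z_p^\times$ gives the ordinary Eisenstein family. So $\Phi_j$ is congruent modulo $p^{j-1}$ to the specialization of an integral family of cusp forms of tame level $N_g$.

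The family $\mathbf g$ is new of level $N_g$. By Hida theory, a non-zero multiple $\eta_0$ of its idempotent lies in the integral ordinary Hecke algebra of that level, and $\eta_0$ does not depend on $q$. Apply this operator to $\Phi_j$ and take the first Fourier coefficient. It follows that $\eta_0(1-\beta_j/\alpha_j)^{-1}$ times (2) is analytic. Lemma 2.1 finishes the proof. ∎

## 3. An equivariant Cauchy kernel

In §§3–5, $H$ may be any Galois number field containing $K$ and unramified at $p$. Fix $K\subset E\subset H$ with $[E:K]=n$, and an auxiliary prime $q$. Write $\mathrm N=\mathrm N_{E/K}$.

Let $Q$ be the set of the $d=2n$ primes of $E$ above $q$, with generators $\varpi_{\mathfrak Q}$. Let $\Gamma_0\simeq\mathbb Z^{n-1}$ be a complement of $\mu_E$ in $\mathcal O_E^\times$, and put
$$\Gamma=\Gamma_0\times\prod_{\mathfrak Q\in Q}\varpi_{\mathfrak Q}^{\mathbb Z}.$$
We fix ordered bases of these groups. Signs $\pm$ depend only on $n$ and on these choices. For a $\Gamma$-module $M$, let $M(i)$ be its twist by $\mathrm N^i$. Fix a multiple $k\ge n+2$ of $|\mu_K|$.

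### 3.1. Construction

Let $\mathfrak a$ be an ideal of $E$ prime to $pq$. For fractional ideals $\mathfrak b$ agreeing with $\mathfrak a$ away from $q$, the abelian schemes $A_{\mathfrak b}=\mathfrak b\otimes_{\mathcal O_K}A_0$ form a system of étale isogenies on which $\Gamma$ acts. We have $A_{\mathfrak b}(\mathbb C)=\mathbb C^n/\Omega\mathfrak b$, with coordinates $z_i$ satisfying $\gamma^*z_i=\sigma_i(\gamma)z_i$.

Since $E$ is unramified at $p$, the $\partial_i=\partial/\partial z_i$ form a basis of the Lie algebra over $\mathcal O_0$. Put $\Delta=\partial_1\cdots\partial_n$.

Let $\mathcal H$ be the $n$-th local cohomology of the structure sheaf along the zero section. The class $\delta=[1/(z_1\cdots z_n)]$ generates the submodule killed by the ideal of that section, so it is integral. The class $\delta_k=\Delta^{k-1}\delta$ spans a copy of $\mathcal O_0(-k)$ in $\mathcal H$.

Consider the complexes of $\Gamma$-modules
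$$\mathcal R=\varinjlim_{\mathfrak b}R\Gamma(A_{\mathfrak b},\mathcal O_{A_{\mathfrak b}}),\qquad\mathcal R^\circ=\varinjlim_{\mathfrak b,D}R\Gamma(A_{\mathfrak b}\setminus D,\mathcal O_{A_{\mathfrak b}}),$$
where $D$ runs over finite sets of $q$-power torsion sections. Let $\mathcal S$ be the module of locally constant, compactly supported functions on $E\otimes\mathbb Q_q$, with $(\gamma^*\phi)(v)=\phi(\gamma v)$. Localization gives a triangle
$$\mathcal S\otimes\mathcal H[-n]\to\mathcal R\to\mathcal R^\circ .$$

**Proposition 3.1.** *There is $\xi\in\mathrm{Ext}^{n-1}_{\mathcal O_0[\Gamma]}(\mathcal S(-k),\mathcal R^\circ)$ with residue $\phi\mapsto\phi\otimes\delta_k$.*

*Proof.* The obstruction is a morphism $\mathcal S(-k)[-n]\to\mathcal R$ which factors through $\Delta^{k-1}:\mathcal R(1-k)\to\mathcal R$. The cohomology of $\mathcal R$ lies in degrees $0,\dots,n$. It is torsion-free and is represented over $\mathbb C$ by constant forms, so $\Delta$ kills it. By truncation, a composite of $n+1$ such maps vanishes in the derived category. ∎

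### 3.2. Complex evaluation

Let $\phi\in\mathcal S$ be $\Gamma_0$-invariant with $\phi(0)=0$. Then $\xi(\phi)$ is a $\Gamma_0$-equivariant class of degree $n-1$ on some $A_{\mathfrak b}\setminus D$. It has no residue at $0$, so it extends uniquely across $0$. Let $\xi(\phi;j)\in\mathcal O_0$ be obtained by restricting $\Delta^{j-k}\xi(\phi)$ to $0$ and evaluating on the fundamental class $[\Gamma_0]$.

**Proposition 3.2.** *For $j>k$,*
$$\xi(\phi;j)=\pm\left(\frac{(j-1)!}{\Omega^j}\right)^n\sum_{0\ne v\in\mathfrak a[1/q]/\Gamma_0}\frac{\phi(v)}{\mathrm N(v)^{j}}.$$

*Proof.* Let $T=\{t\in\mathbb R_{>0}^n:\prod t_i=1\}$. The group $\Gamma_0$ acts on it freely and cocompactly by $t_i\mapsto|\sigma_i(\gamma)|^{-2}t_i$. The equivariant coherent cohomology of a stable open set $Y$ is computed by invariant forms on $Y\times T$ in $d\bar z$ and $dt$, with differential $\mathbf d=\bar\partial_z+d_t$.

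Put $s_i=t_i\bar z_i$ and consider the Cauchy–Fantappiè form on $(\mathbb C^n\setminus0)\times T$,
$$\kappa=(n-1)!\,\frac{\sum_i(-1)^{i-1}s_i\bigwedge_{l\ne i}\mathbf ds_l}{(\sum_i s_iz_i)^n}.$$
It is closed. For fixed $t$ it is a Bochner–Martinelli kernel, with residue $\pm\delta$.

The forms $\kappa_j=\Delta^{j-1}\kappa$ are $\Gamma_0$-invariant when $|\mu_K|$ divides $j$, and their coefficients are $O(|z|^{-nj})$. So for $j=k$ and all larger such $j$, the series
$$\Xi_j=\sum_{v\in\mathfrak a[1/q]}\phi(v)\,\kappa_j(z-\Omega v,t)$$
converges to a closed invariant form.

The classes $\xi(\phi)$ and $\pm\Xi_k$ have the same residues. Their difference therefore comes from the complete torus, where it is represented by forms constant in $z$. Hence $\Delta^{j-k}\xi(\phi)=\pm\Xi_j$, and unfolding gives
$$\xi(\phi;j)=\pm\sum_{v\bmod\Gamma_0}\phi(v)\int_T\kappa_j(-\Omega v,t).$$

Put $\theta_i=s_iz_i/\sum_l s_lz_l$. If no $z_i$ vanishes, the $\theta_i$ identify $T$ with the open simplex, and
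$$\kappa_j=(-1)^{n(j-1)}(nj-1)!\,\frac{(\theta_1\cdots\theta_n)^{j-1}\,\mathbf d\theta_2\wedge\dots\wedge\mathbf d\theta_n}{(z_1\cdots z_n)^j}.$$
The integral of $(\theta_1\cdots\theta_n)^{j-1}$ over the simplex is $(j-1)!^n/(nj-1)!$. Since $j$ is even, the formula follows. ∎

## 4. The class of the origin in a formal torus

The $A_{\mathfrak b}$ have a common formal group $\hat A$. Over $\mathcal O$ it is a formal torus, and the trace identifies its character group with $X=\mathcal O_E\otimes_{\mathcal O_K}\mathcal O_{K,\mathfrak p}$. The character $y\in X$ is the function $\exp(\sum y_iz_i)$, where $y_i=\Omega_p^{-1}\sigma_i(y)$.

The coordinate ring $\mathcal M=\mathcal O[[t_1,\dots,t_n]]$ of $\hat A$ is the ring of measures on $X$. The operator $\Delta$ acts on it as multiplication by $\nu=y_1\cdots y_n$. The unit group $X^\times$ has Haar volume $\mathrm{vol}(E)$ in $X$. It acts on $\hat A$, and the functional
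$$m_0:\mathcal M(k)\to\mathcal O,\qquad\mu\mapsto\int_{X^\times}\nu^{-k}d\mu$$
is invariant.

Let $\Gamma'$ be a free abelian group of finite rank with a homomorphism to $X^\times$. The invariant element $\delta_k\in\mathcal H(k)$ defines an equivariant local cohomology class of degree $n$. Let $b\in H^n(\Gamma',\mathcal M(k))$ be its image after forgetting supports.

**Proposition 4.1.** *In $H^n(\Gamma',\mathcal O)=\bigwedge^n\mathrm{Hom}(\Gamma',\mathcal O)$ we have*
$$m_0(b)=\pm\,\mathrm{vol}(E)\,\log_p\sigma_1\wedge\dots\wedge\log_p\sigma_n .$$

*Proof.* **Step 1: a cocycle.** Let $\mathcal D\supset\mathcal M$ be the ring of power series over $F$ converging on the open unit polydisc. By Amice's theorem [Am] it is the ring of locally analytic distributions on $X$.

The $z_i$ lie in $(t_1,\dots,t_n)\mathcal D$. So our class maps to the equivariant cohomology of $\mathcal D(k)$ with supports in $\{z_1=\dots=z_n=0\}$. We compute this group with the Čech complex of the $z_i$ and the Koszul complex of a basis $(\gamma_l)$ of $\Gamma'$.

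Take an exterior algebra on generators $e_i$ and $f_l$, and write $z_I=\prod_{i\in I}z_i$. The class is represented by
$$\mathbf F=\sum_{|I|+|J|=n}F_{I,J}\,e_If_J,\qquad F_{I,J}\in\mathcal D[1/z_I](k),$$
subject to
$$\Big(\sum_ie_i+\sum_l(\gamma_l-1)f_l\Big)\wedge\mathbf F=0.\tag{3}$$
The terms with $I=\emptyset$ represent the image of $b$.

Let $F_{\rm top}$ be the term with $J=\emptyset$. We may expand it in the $z_i$ at any $\zeta\in\hat A[p]$, since the $z_i$ are invariant under translation by $\zeta$. The part of this expansion with all exponents negative is $\pm\delta_k$ if $\zeta=0$. It is zero otherwise, because the class is supported on $t=0$.

**Step 2: limits of Taylor coefficients.** Let $\mathbf j=(j_i)=j\mathbf a$ with $\mathbf a\in\mathbb Z_{>0}^n$ fixed. Let $\ell_{\mathbf j}(F)$ be $\prod(j_i-k)!$ times the coefficient of $\prod z_i^{j_i-k}$ in the expansion of $F$ at $0$. If $F=\mu/z_I^c$ with $c\ge k$, then
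$$j_I\,\ell_{\mathbf j}(F)=\prod_{i\in I}\frac{j_i\,(j_i-k)!}{(j_i-k+c)!}\int_X y^{\mathbf j}\,\nu^{-k}y_I^c\,d\mu .$$
Each factor in the product tends to $(-1)^{k-1}/\big((k-1)!\,(c-k)!\big)$.

On each coset of $pX$ the integrand converges in the Gauss norm. On a coset of units, $y^{\mathbf j}\to1$. On any other coset some $y_i$ has norm less than $1$, and the integrand tends to $0$. Hence
$$\lambda_I(F)=\lim j_I\,\ell_{\mathbf j}(F)$$
exists and is independent of $\mathbf a$. Moreover $\lambda_\emptyset=m_0$ on $\mathcal M(k)$.

Expand the characteristic function of $X^\times$ as $\sum_{\zeta\in\hat A[p]}c_\zeta\,\zeta$, so that $c_0=\mathrm{vol}(E)$. For $I=\{1,\dots,n\}$ the formula above becomes
$$\lambda_I(F)=\Big(\frac{(-1)^{k-1}}{(k-1)!}\Big)^n\sum_\zeta c_\zeta\cdot\big(\text{coefficient of }z_I^{-k}\text{ in }F\text{ at }\zeta\big).$$
Since $\delta_k=\big((-1)^{k-1}(k-1)!\big)^nz_I^{-k}$, we get $\lambda_I(F_{\rm top})=\pm\mathrm{vol}(E)$.

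**Step 3: linear algebra.** We have $\ell_{\mathbf j}(\gamma F)=\prod\sigma_i(\gamma)^{j_i}\,\ell_{\mathbf j}(F)$. Apply $\ell_{\mathbf j}$ to (3), substitute $j_ie_i$ for $e_i$, divide by $j$ and take the limit. With
$$\mathbf c=\sum\lambda_I(F_{I,J})\,e_If_J,\qquad \mathbf v_i=e_i+\sum_l\log_p\sigma_i(\gamma_l)\,f_l,$$
the result is $(\sum a_i\mathbf v_i)\wedge\mathbf c=0$.

This holds for every $\mathbf a$, so each $\mathbf v_i$ kills $\mathbf c$. The $\mathbf v_i$ are linearly independent and $\mathbf c$ has degree $n$. Hence $\mathbf c$ is a multiple of their product, and Step 2 gives
$$\mathbf c=\pm\,\mathrm{vol}(E)\,\mathbf v_1\wedge\dots\wedge\mathbf v_n .$$
The terms with $I=\emptyset$ give the proposition. ∎

## 5. A refined class number formula

Let $\Gamma'=\Gamma\times a^{\mathbb Z}$, a group of rank $n+d$. The new generator $a$ maps to $1+p\in X^\times$ and acts trivially on $\mathcal S$. Let $I=(x,S)\subset\mathcal A_r$.

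For $\mathfrak Q\in Q$ above a prime $\mathfrak q$ of $K$, define a character of $E_{\mathfrak Q}^\times=\mathbb Q_q^\times$ by
$$\Psi_{\mathfrak Q}(v)=[\mathfrak q]^{\,j\,\mathrm{ord}_q(v)}\,\varepsilon(v)\in 1+I .$$
Modulo $I^2$ it equals $1+\ell_{\mathfrak Q}(v)$, where
$$\ell_{\mathfrak Q}(v)=j\,\mathrm{ord}_q(v)\log_p[\mathfrak q]+S\,\mathrm{ind}(v).$$
Put $\ell_{\mathfrak Q}(a)=0$. Let $M_E$ be the square matrix of the homomorphisms $\log_p\sigma_i$ and $\ell_{\mathfrak Q}$ on the basis of $\Gamma'$.

**Theorem 5.1.** *The function $((1+p)^{nj}-1)Z_q(E,j)$ is analytic, and its interpolation $\Theta$ satisfies*
$$\Theta\equiv\pm\frac{h_E}{|\mu_E|}\,\mathrm{vol}(E)\det M_E\pmod{(I^{d+1},p^r)}.$$

The right side is integral: $p\nmid|\mu_E|$, the number $p^n\mathrm{vol}(E)$ is an integer, and the first $n$ rows of $M_E$ are divisible by $p$.

*Proof.* **Step 1: removing the pole.** Fix $\mathfrak a$. Restrict $\xi$ to the complement $Y^\circ$ of the zero section in $\mathrm{Spec}\,\mathcal M$. Its residue there is $\phi\mapsto\phi(0)\delta_k$, which is invariant under $\Gamma'$. So $(a-1)\xi$ has no residue, and comes from a unique class
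$$\xi_a\in H^{n-1}\big(\Gamma,\mathrm{Hom}(\mathcal S,\mathcal M(k))\big).$$

Write cochains of $\Gamma'$ as pairs of cochains of $\Gamma$, with differential $(u,u')\mapsto(du,(a-1)u-du')$. At the level of cochains, $(a-1)\xi=\xi_a+du'$ for some $u'$. Then $(\xi,u')$ lifts the residue to $R\Gamma(Y^\circ,\mathcal O_{Y^\circ})$ and has coboundary $(0,\xi_a)$. By the definition of $b$,
$$[(0,\xi_a)]=\pm\,b\circ\mathrm{ev}_0\quad\text{in }H^n\big(\Gamma',\mathrm{Hom}(\mathcal S,\mathcal M(k))\big),\tag{4}$$
where $\mathrm{ev}_0(\phi)=\phi(0)$.

**Step 2: interpolation.** Define
$$m:\mathcal M(k)\to\mathcal O\langle x\rangle,\qquad\mu\mapsto\int_{X^\times}\nu^{j-k}d\mu .$$
It transforms by $\Psi(\gamma)=\mathrm N(\gamma)^j$ and reduces to $m_0$ modulo $x$. At integers $j$ it is congruent to $(\Delta^{j-k}\mu)(0)$ modulo $p^{j-k}$.

Let $\phi_\varepsilon$ equal $\prod\Psi_{\mathfrak Q}$ on $(\mathcal O_E\otimes\mathbb Z_q)^\times$ and zero elsewhere. Sort the ideals of $E$ by classes and apply Proposition 3.2. This shows that the function in the theorem is analytic, with
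$$\Theta=\pm\frac1{|\mu_E|}\sum_{\mathfrak a}[\mathrm N\mathfrak a]^j\,\varepsilon(\mathbf N\mathfrak a)^{-1}\,\Theta_{\mathfrak a},\qquad\Theta_{\mathfrak a}=\big\langle m(\xi_a)(\phi_\varepsilon),[\Gamma_0]\big\rangle .$$
The coefficients $[\mathrm N\mathfrak a]^j\varepsilon(\mathbf N\mathfrak a)^{-1}$ lie in $1+I$. It therefore suffices to prove $\Theta_{\mathfrak a}\equiv\pm\mathrm{vol}(E)\det M_E$, with a sign independent of $\mathfrak a$. We work modulo $p^r$.

**Step 3: the leading term.** Let $\mathbb Q_q^\times$ act on functions by $(\gamma*\phi)(v)=\Psi_{\mathfrak Q}(\gamma)^{-1}\phi(\gamma v)$. Following [DS], consider the cocycles
$$o_{\mathfrak Q}(\gamma)=\Psi_{\mathfrak Q}\cdot(1_{\gamma^{-1}\mathbb Z_q}-1_{\mathbb Z_q}),\qquad o'_{\mathfrak Q}(\gamma)=o_{\mathfrak Q}(\gamma)-(\gamma*1_{\mathbb Z_q}-1_{\mathbb Z_q}).$$
For $\gamma\in\Gamma$ the absolute norm $\mathbf N\gamma$ is a power of $q$, so $\prod\Psi_{\mathfrak Q}(\gamma)=\Psi(\gamma)$. Hence $\bigcup o_{\mathfrak Q}$ pairs with $m(\xi_a)$.

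The cocycle $o_{\mathfrak Q}$ takes values in the span of the functions $\Psi_{\mathfrak Q}1_{q^i\mathbb Z_q^\times}$. This span is the regular representation of $\mathbb Z=\mathbb Q_q^\times/\mathbb Z_q^\times$, and $o_{\mathfrak Q}$ is inflated from the generator of its first cohomology. By Shapiro's lemma, the cap product of $\bigcup o_{\mathfrak Q}$ with $[\Gamma]$ is $\pm[\Gamma_0]\otimes\phi_\varepsilon$. Since $o_{\mathfrak Q}$ and $o'_{\mathfrak Q}$ are cohomologous,
$$\Theta_{\mathfrak a}=\pm\Big\langle m(\xi_a)\cup\bigcup_{\mathfrak Q}o'_{\mathfrak Q},\,[\Gamma]\Big\rangle .$$

The function $o'_{\mathfrak Q}(\gamma)$ takes values in $I$. Its value at $0$ is $1-\Psi_{\mathfrak Q}(\gamma)^{-1}\equiv\ell_{\mathfrak Q}(\gamma)$ modulo $I^2$. So modulo $I^{d+1}$ we may replace $m$ by $m_0$, and (4) gives
$$\Theta_{\mathfrak a}\equiv\pm\Big\langle m_0(b)\cup\bigcup_{\mathfrak Q}\ell_{\mathfrak Q},\,[\Gamma']\Big\rangle .$$
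By Proposition 4.1 this is $\pm\mathrm{vol}(E)\det M_E$. ∎

## 6. Proof of main results

### 6.1. Choice of the auxiliary primes

Let $U=\mathcal O_H^\times\otimes\mathbb Q$ and $U^+=U\oplus\mathbb Qa$. By the unit theorem there is an isomorphism $\iota:\mathbb Q[G]\to U^+$, which we fix independently of $p$.

Put $H_{\mathfrak p}=H\otimes_KK_{\mathfrak p}$, and let $A:U^+\otimes\mathbb Q_p\to H_{\mathfrak p}$ be the logarithm. Its source and target are both regular representations, so $\ker A\simeq\mathrm{coker}\,A$. Taking traces shows that $\ker A\subset U\otimes\mathbb Q_p$.

Choose a normal basis generator $y$ of $H_{\mathfrak p}$ close to $0$. Its trace $\lambda\in\mathbb Q_p$ is non-zero. Every $G$-homomorphism $U\otimes\mathbb Q_p\to H_{\mathfrak p}$ has the form
$$u\mapsto\sum_{\sigma\in G}\varphi(\sigma^{-1}u)\,\sigma y\tag{5}$$
for a linear form $\varphi$. By semisimplicity, we can choose $\varphi:\mathcal O_H^\times\to\mathbb Z_p$ such that (5) induces an isomorphism $\ker A\to\mathrm{coker}\,A$.

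**Lemma 6.1.** *For each $r$ there are an auxiliary prime $q_r$ of level $r$ and a prime $\mathfrak Q_r=(\varpi_r)$ of $H$ above it such that, modulo $p^r$,*
$$\varpi_r\equiv\big(\exp y,\ \exp(-\lambda/|G|)\big)\ \text{ in }H_{\mathfrak p}\times H_{\bar{\mathfrak p}},\qquad \mathrm{ind}(u\bmod\mathfrak Q_r)\equiv\varphi(u)\ \text{ for }u\in\mathcal O_H^\times .$$

*Proof.* The prescribed element has norm $1$. It therefore defines an element of the Galois group of the ray class field of $H$ modulo $p^r$ which fixes $H_r=H(\mu_{p^r})$.

As $H$ is unramified at $p$, we have $\mathrm{Gal}(H_r/H)=(\mathbb Z/p^r)^\times$ and $H^1(\mathrm{Gal}(H_r/H),\mu_{p^r})=0$. So the extension of $H_r$ generated by the $p^r$-th roots of $\mathcal O_H^\times$ has group $\mathrm{Hom}(\mathcal O_H^\times,\mu_{p^r})$.

The element $-1\in(\mathbb Z/p^r)^\times$ acts on this group by inversion, and acts trivially on the ray class group. The two extensions of $H_r$ are thus linearly disjoint. By Chebotarev's theorem, there is a prime of degree one with the given ray class and with Kummer symbol $\zeta_{p^r}^{\varphi}$. Define $\mathrm{ind}$ by the power residue symbol at this prime. ∎

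### 6.2. Passage to the limit

Fix a non-principal ultrafilter on the levels $r$. Let $\mathcal O^*$ be the inverse limit over $i$ of the ultrapowers of $\mathcal O/p^i$. It is a complete discrete valuation ring containing $\mathcal O$. Let $F^*$ be its fraction field.

Taking limits coefficientwise, and then substituting $x=j/w$ and $S=js$, gives ring homomorphisms
$$\prod_r\mathcal A_r/p^r\longrightarrow\mathcal O^*[[x,S]]\longrightarrow\mathcal B=F^*[[s]]((j)).$$

The elements $(1+p)^{nj}-1$ and $\tilde\eta$ are invertible in $\mathcal B$. So is the limit of $\mathcal E_N$. Indeed it is a product of factors with leading coefficient $1-\zeta$, where $\zeta\ne1$, or $\log_p[\mathfrak l]-cs$, where $\log_p[\mathfrak l]\neq0$.

Theorem 5.1 and Proposition 2.3 therefore define limits $Z^*(W)\in\mathcal B$ of the $Z_{q_r}(W,j)$, whenever $W$ is a sum of permutation representations and conjugates of $\rho^\vee$. These limits are well defined and multiplicative in $W$. To see this, clear denominators and use the uniqueness of interpolation.

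Setting $S=0$ in $Z_q(W,j)$ gives $Z(W,j)$ without its Euler factors at $q$. In particular $Z(W,j)$ is meromorphic. The logarithms of the two primes of $K$ above $q_r$ tend to $\lambda$ and $-\lambda$. Hence
$$Z^*(W)\big|_{s=0}=\big((1-e^{-\lambda j})(1-e^{\lambda j})\big)^{\dim W}\,\tilde Z(W).\tag{6}$$

We take the conjugates of $\varpi_r$, and their norms to subfields, as generators of the primes above $q_r$. Divide the rows $\ell_{\mathfrak Q}$ of the limit of $M_E$ by $j$, and call the result $M_E^*(s)$. For $E=H$ this is a $G$-equivariant matrix
$$M_H^*(s)=\begin{pmatrix}A&B\\ sC&D_0+sD_1\end{pmatrix}.$$
The first block of columns corresponds to $U^+$ and the second to the conjugates of $\varpi_r$. The matrix $D_0$ is diagonal, with entry $\lambda$ for $\sigma\in G$ and $-\lambda$ for the other $\sigma\in\mathrm{Gal}(H/\mathbb Q)$.

Using $\iota$, we view $M_H^*$ as an endomorphism of $\mathcal X=F^*[s][G]^3$. Put
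$$P(W)=\det\big(M_H^*\mid(\mathcal X\otimes W)^G\big)\in F^*[s].$$
This is multiplicative in $W$. The matrix $M_E^*$ is the restriction of $M^*_H$ to the invariants of $\mathrm{Gal}(H/E)$. So $\det M_E^*$ equals $P(\mathrm{Ind}_E^K1)$ times a non-zero rational number which, up to sign, depends only on $E$ and $\iota$.

**Lemma 6.2.** *For every $W$, the polynomial $P(W)$ is non-zero.*

*Proof.* It suffices to treat the regular representation. In $F^*[[s]]$ we have
$$\det M_H^*=\det(D_0+sD_1)\cdot\det\big(A-sBD_0^{-1}C+O(s^2)\big).$$
By Lemma 6.1, the terms of $BD_0^{-1}C$ with $\sigma\in G$ add up to $\lambda^{-1}$ times the map (5). The other terms take values in the scalars of $H_{\mathfrak p}$, which lie in the image of $A$.

So $BD_0^{-1}C$ induces an isomorphism $\ker A\to\mathrm{coker}\,A$. The coefficient of $s^{\dim\ker A}$ in the determinant is therefore non-zero. ∎

### 6.3. Proof of Theorem B

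Take for $H$ the Galois closure of $E$ over $\mathbb Q$. Theorem 5.1 gives
$$Z^*(E)=\pm\frac{h_E\,\mathrm{vol}(E)}{|\mu_E|\,n\log_p(1+p)}\,\det M_E^*(s)\;j^{2n-1}+O(j^{2n}).\tag{7}$$
At $s=0$ the matrix is block triangular, with determinant $\pm\lambda^{2n}\,n\log_p(1+p)\,R_{\mathfrak p}(E)$. Comparing with (6),
$$\tilde Z(E)=\pm\frac{h_ER_{\mathfrak p}(E)}{|\mu_E|}\,\mathrm{vol}(E)\,j^{-1}+O(1).$$
This is Theorem B. ∎

### 6.4. Proof of Theorem A

Return to the field $H$ of the introduction; formula (7) holds for all its subfields $E\supset K$. Let $W=\bigoplus_{\tau\in\mathcal T}(\rho^\tau)^\vee$. Its character is rational, and $W^G=0$ by (H3). By Artin's induction theorem there are $m\ge1$ and subfields $E_i,E_i'$ with
$$W^{\oplus m}\oplus\bigoplus_i\mathrm{Ind}_{E_i}^K1\simeq\bigoplus_i\mathrm{Ind}_{E'_i}^K1 .$$
Taking invariants shows that the two sums have the same number of terms.

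Apply $Z^*$ and use (7). By Lemma 6.2 the leading coefficients in (7) are non-zero, and the factors $j\log_p(1+p)$ cancel. We obtain
$$Z^*(W)^m=\pm\,c_0\,\big(\mathrm{vol}(W)P(W)\,j^{2\dim W}\big)^m+\text{higher order terms},$$
where $c_0\in\mathbb Q^\times$ does not depend on $p$. We may assume that $L$ contains all $m$-th roots of $\pm c_0$. Since $F^*[[s]]$ is a domain,
$$Z^*(W)=c\,\mathrm{vol}(W)P(W)\,j^{2\dim W}+\text{higher order terms},\qquad c\in L^\times .$$

All coefficients of $Z^*(W)$ lie in $F^*[[s]]$, by Proposition 2.3, so we may set $s=0$. We have
$$P(W)(0)\doteq\lambda^{2\dim W}\det\big(\log_p\otimes1:(U\otimes W)^G\to W\otimes\mathbb C_p\big).$$
By Frobenius reciprocity, restriction to $\rho=V_g^\beta\otimes V_h$ identifies $\mathrm{Hom}_{G_{\mathbb Q}}(V_g\otimes V_h,U\otimes L)$ with $(U\otimes\rho^\vee)^G$. The last determinant is therefore $\prod_\tau R(g^\tau_\alpha,h^\tau)$. As $\mathrm{vol}(W)\in\mathbb Q^\times$, formula (6) gives
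$$\lim\prod_{\tau}Z\big((\rho^\tau)^\vee,j\big)\doteq\prod_\tau R(g_\alpha^\tau,h^\tau).$$

Finally, apply Lemmas 2.1 and 2.2 to each pair $(g^\tau,h^\tau)$. An Euler factor in Lemma 2.2 tends to an element of $L^\times$ if $\alpha\gamma\ne1$. It is asymptotic to $j\log_p[\bar{\mathfrak p}]$ if $\alpha\gamma=1$. This proves both formulas. ∎

### 6.5. Proof of Theorem A′

The hypothesis says that $\det\rho=1$. So the image of $\rho$ lies in a binary tetrahedral, octahedral or icosahedral group. Its traces lie in $\mathbb Q$, $\mathbb Q(\sqrt2)$ or $\mathbb Q(\sqrt5)$ respectively, and $|\mathcal T|\le2$.

In case 1 the projective image of $\rho$ is $A_4$, so $|\mathcal T|=1$ and Theorem A gives (1). The conjugate of $\rho$ under $\mathrm{Gal}(K/\mathbb Q)$ is its twist by the non-trivial quadratic character $\psi'/\psi$. As $A_4$ has no subgroup of index two, this twist is not isomorphic to $\rho$. Hence $\mathrm{Ind}\,\rho$ is irreducible.

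The obstruction to extracting a square root of $\chi_h$ is a class in $H^2(\mathbb Q,\pm1)=\mathrm{Br}(\mathbb Q)[2]$. Infinitely many imaginary quadratic fields $K$ split it. Over such a field the square roots $\psi$ of $\chi_h^{-1}$ form a torsor under the quadratic characters, and infinitely many of them satisfy $\psi\ne\psi'$. ∎

## 7. An example and the remaining cases

Let $h$ be an octahedral newform of level $283$ with quadratic nebentype [Se]. Its nebentype and the quadratic subfield of its $S_4$-extension both correspond to $K=\mathbb Q(\sqrt{-283})$. Theorem A′ proves (1) for $g=\theta(\psi)$, for every quadratic character $\psi\ne\psi'$ of $K$, at all split primes $p\ge5$ not dividing $N$ with $\alpha\neq\beta$ and $e=0$.

Hypothesis (H1) is used in an essential way. The method says nothing when $g$ itself is exotic. When $p$ is inert in $K$, the relevant $p$-adic Hecke $L$-functions now exist [KS2], but the Hida family through $g_\alpha$ is no longer a family of theta series of $K$, and Lemma 2.2 is lost.

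The simplest case that Theorem A leaves open is the following.

**Question 7.1.** Let $h$ be icosahedral and $\psi^2\chi_h|_{G_K}=1$. Does (1) hold separately for each of the two factors in Theorem A?
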